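\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}

\title{Framed covers and multiplicities of set-theoretic complete intersections}
\author{Claude}
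\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivic fundamental classes are twisted by the virtual tangent bundle.
We show that on an affine scheme this twist can always be removed by a finite flat cover: every virtual bundle of rank zero pulls back to the virtual tangent bundle of such a cover.
In characteristic zero, every smooth affine variety is therefore finitely covered by a smooth complete intersection, and every smooth projective variety by a smooth variety with the Chern classes of a complete intersection.
The degrees of these covers are constrained by Todd denominators.
As an application we construct, for each $d\ge2$, a smooth $d$-dimensional subvariety of $\AA^{d+2}_\CC$ on which any complete intersection structure has multiplicity divisible by $\lcm(1,\dots,\lfloor d/2\rfloor+1)$.
Thus Murthy's question on set-theoretic complete intersections has no positive answer with multiplicities bounded in terms of the codimension.
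\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Historical background.}
In 1975 Murthy asked whether every local complete intersection in affine space is a set-theoretic complete intersection \cite{Mur}.
Ferrand and Szpiro answered this for curves in three-space \cite{Fer,Szp}, and Mohan Kumar for curves in any affine space \cite{MK}.
Boraty\'nski treated subschemes with trivial normal bundle \cite{Bor}.
See \cite{BMS} for surfaces, \cite{Sch} for the analytic problem, and \cite{MZ} for recent work.
The method is to thicken the subscheme until its normal bundle becomes trivial.
The thickenings are small: the multiplicity is $2$ for space curves, and $(c-1)!$ in Boraty\'nski's theorem in codimension $c$.

The normal bundle is also the obstacle in the theory of fundamental classes.
D\'eglise, Jin and Khan \cite{DJK} attach to a smoothable lci morphism a class with coefficients in the motivic sphere spectrum, twisted by the virtual tangent bundle.
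An untwisted class requires a framing, that is, a trivialization of this virtual bundle.
Finite flat morphisms with a framing are the building blocks of motivic infinite loop spaces \cite{EHKSY}.

\subsection*{Main problematic.}
A nilpotent thickening of a smooth affine variety $Z$ retracts onto $Z$.
If it is a complete intersection, the retraction is a finite flat cover whose virtual tangent bundle cancels that of $Z$.
This suggests two questions.
Which virtual bundles on $X$ pull back to the virtual tangent bundle $T_f$ of a finite flat lci cover $f:Y\to X$?
And how large must the degree of $f$ be?

\subsection*{Main construction.}
On an affine scheme, the rank is the only obstruction.

\begin{thmi}[Theorem~\ref{thm:main}]
Let $v\in\K_0(X)$ have rank zero.
\begin{enumerate}
\item If $X$ is any affine scheme, there is a finite flat lci cover $f:Y\to X$ with $T_f=f^*v$.
\item Let $X$ be quasi-projective of dimension $d\geq1$ over an infinite field, and let $H$ be an ample and globally generated line bundle.
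There is a finite flat lci cover $f:Y\to X$, of degree dividing a power of $(d+1)!$, such that $T_f-f^*v$ is an integral polynomial in $f^*H$.
If $X$ is smooth and the characteristic is zero, $Y$ can be taken smooth.
\end{enumerate}
\end{thmi}

The obvious tool is the cyclic cover attached to a line bundle $M$, which has virtual tangent bundle $M-M^e$.
Its second Chern character is a negative multiple of $c_1(M)^2$, so in general such classes cannot be cancelled by others of the same kind.
We first pass to a cover on which all the relevant line bundles are monomials in the Chern roots of a \emph{trivial} bundle.
There $M-M^e$ is cancelled by the sum of its conjugates under the symmetric group, and the monoid generated by these classes becomes a group.

\subsection*{Further applications.}
It follows that every local complete intersection in affine space is the image of a complete intersection under a linear projection which is finite and flat over it (Corollary~\ref{cor:affine}).
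Corollary~\ref{cor:projective} is the projective counterpart.

The Riemann--Roch formula bounds the degree of a cover from below by the denominators of a Todd class.
To apply this to Murthy's question in a fixed codimension, one needs subvarieties of small codimension with complicated normal bundle.
We construct them as degeneracy loci.

\begin{thmi}[Theorem~\ref{thm:mult} and Proposition~\ref{prop:towers}]
For every $d\ge 2$ there is a smooth connected closed subvariety $Z\subset\AA^{d+2}_\CC$ of dimension $d$ with the following property.
If a complete intersection in some affine space has reduced scheme isomorphic to $Z$, then its multiplicity is divisible by
\[
\lcm(1,2,\dots,\lfloor d/2\rfloor+1).
\]
If $d\ge4$, no succession of thickenings of Ferrand--Szpiro or Boraty\'nski type turns $Z$ into a complete intersection in $\AA^{d+2}$.
\end{thmi}

By the prime number theorem, this bound is $\exp((1+o(1))d/2)$.

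\subsection*{Related work and further developments.}
Finite covers were used to modify Chern classes by Bloch and Gieseker \cite{BG}, and flat covers are central in the work of Koll\'ar and Voisin \cite{KV}.
The point here is to control the tangent bundle of the cover itself.
Characteristic classes of branched covers of manifolds were studied by Brand \cite{Bra}.
The classes $M-M^e$ are those of the Adams conjecture \cite{Ada}, and the use of Todd denominators goes back to Atiyah and Todd \cite{AT}.
The shears of Subsection~\ref{ss:examples} are due to Gromov \cite{Gro} and Winkelmann \cite{Win}, and lifting homotopies through their composites is Gromov's idea.

The results fall short of the main problems in this area.
They neither prove nor disprove Murthy's conjectural statement, since the covers we construct are not nilpotent thickenings.
They also do not bear on the absolute purity conjecture discussed in \cite{DJK}.

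\subsection*{Contents.}
Section~\ref{s:covers} introduces framed covers, two elementary constructions and the Todd condition.
Section~\ref{s:construction} proves the existence theorem.
Section~\ref{s:applications} contains its consequences and the examples in codimension two.

\subsection*{Conventions.}
\begin{enumerate}
\item A \emph{cover} is a finite locally free lci morphism of constant positive degree.
\item $\K_0(X)$ is the Grothendieck ring of vector bundles.
We use the same letter for a bundle, its class and their pullbacks.
For a line bundle $H$, the subring generated by $H$ is written $\ZZ[H]$.
\item $\PP(F)$ is the bundle of lines in $F$.
\item If $f:Y\to X$ factors as a regular closed immersion $Y\to P$ followed by a smooth morphism, then $T_f=T_{P/X}|_Y-N_YP\in\K_0(Y)$.
One has $T_{f\circ g}=T_g+g^*T_f$.
\end{enumerate}

\section{Covers and virtual tangent bundles}\label{s:covers}

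\subsection{Framed covers}

\begin{df}
Let $v\in\K_0(X)$ have rank zero.
A cover $f:Y\to X$ is \emph{$v$-framed} if $T_f=f^*v$ in $\K_0(Y)$.
\end{df}

\begin{num}\label{num:settings}
We work in one of two settings.
\begin{itemize}
\item[(A)] $X$ is an affine scheme and $H=\cO_X$.
\item[(Q)] $X$ is quasi-projective of dimension $d\geq1$ over an infinite field $k$, and $H$ is an ample and globally generated line bundle.
\end{itemize}
Both are stable under passing to a cover.
The \emph{smooth case} is (Q) with $X$ smooth and $k$ of characteristic zero.
If $X$ is affine, one may take $H=\cO_X$ in (Q).
\end{num}

\begin{num}\label{num:unipotent}
Suppose that a line bundle $M$ is generated by $N$ sections.
Their Koszul complex is exact, so $(1-M)^N=0$ in $\K_0(X)$.
In particular $M^{-1}\in\ZZ[M]$.
Expanding, and using $\sum_e(-1)^e\binom Ne=0$, we get
\begin{equation}\label{eq:unipotent}
M-1=-\sum_{e=2}^N(-1)^e\binom Ne\,(M-M^e).
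\end{equation}
In setting (Q), a globally generated line bundle is generated by $d+1$ general sections, so we may take $N=d+1$.
\end{num}

\subsection{Two elementary covers}

\begin{lm}\label{lm:root}
Let $M$ be a globally generated line bundle on $X$ and let $e\ge2$.
There is an $(M-M^e)$-framed cover $Y\to X$ of degree $e$.
In the smooth case, $Y$ can be taken smooth.
\end{lm}

\begin{proof}
Let $t$ be the tautological section on the total space of $M$.
For $b\in\Gamma(X,M^e)$, the equation $t^e=b$ defines a cover $Y$ of degree $e$ with normal bundle $M^e$.
The relative tangent bundle of the total space is $M$, which gives the first claim.
In the smooth case, Bertini's theorem allows us to choose $b$ with zero scheme a smooth (possibly empty) divisor.
Then $Y$ is smooth.
\end{proof}

\begin{lm}\label{lm:split}
Let $F$ be a vector bundle of rank $s\ge2$ on $X$.
There are a cover $g:Y\to X$, a line subbundle $L\subset g^*F$ and integers $n_j,a_j$ such that
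\[
T_g=F\cdot L^{-1}-1-\sum_{j=1}^{s-1}L^{-n_j}H^{a_j}.
\]
In setting \textup{(Q)}, the degree can be taken to be a power of $2$.
In the smooth case, $Y$ can moreover be taken smooth.
\end{lm}

\begin{proof}
Let $L=\cO(-1)$ on $\PP(F)$, so that $T_{\PP(F)/X}=F\cdot L^{-1}-1$.
We cut $\PP(F)$ successively by $s-1$ sections of bundles $L^{-n_j}H^{a_j}$, with $n_j>0$, in such a way that each section lowers the dimension of every fibre.
The fibres are then complete intersections at each stage, and each section is a nonzerodivisor on them.
By the fibrewise criterion, each stage is flat and lci over $X$.
The last stage is a cover of degree $\prod n_j$ with the stated tangent class.

It remains to find the sections.
In setting (A) we use \cite[Theorem~5.1]{GLL}: on a projective scheme of finite presentation over an affine scheme, every sufficiently large power of $\cO(1)$ has a section whose zero scheme contains no positive-dimensional irreducible component of any fibre.

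In setting (Q), choose $a$ such that $F^\vee\otimes H^a$ is globally generated.
This gives a closed immersion $\PP(F)\subset\PP^N\times X$ under which $\cO_{\PP^N}(1)$ restricts to $L^{-1}H^a$.
Let $n\ge d$ be a power of $2$, and let $W$ be the space of forms of degree $n$ on $\PP^N$.
Suppose that $P\subset\PP^N\times X$ is the current stage, with fibres of pure dimension $\delta\ge1$.
Any $n+1$ distinct points impose independent conditions on $W$.
Hence the forms vanishing on a given component of a geometric fibre of $P$ have codimension at least $n+1$.
The set
\[
\{(x,w)\in X\times W:\ \dim (P_x\cap V(w))=\delta\}
\]
therefore has dimension at most $d+\dim W-n-1<\dim W$, and a general $w$ lowers the dimension of every fibre.
In the smooth case, $P\cap V(w)$ is smooth for general $w$ by Bertini's theorem.
\end{proof}

\subsection{The Todd condition}

\begin{prop}\label{prop:todd}
Let $X$ be smooth and quasi-projective over a field, and let $f:Y\to X$ be a $v$-framed cover.
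Then
\[
\ch(f_*\cO_Y)=\deg(f)\cdot\td(v)\quad\text{in }\CH^*(X)_\QQ.
\]
\end{prop}

\begin{proof}
The Riemann--Roch transformation $\tau$ commutes with proper pushforward, and satisfies $\tau_Y(f^*\alpha)=\td(T_f)\cap f^*\tau_X(\alpha)$ for $f$ lci \cite[Theorem~18.2]{Ful}.
By the projection formula,
\[
\ch(f_*\cO_Y)\cap\tau_X(\cO_X)=\tau_X(f_*\cO_Y)
=f_*\big(f^*\td(v)\cap f^*\tau_X(\cO_X)\big)
=\deg(f)\td(v)\cap\tau_X(\cO_X).
\]
Finally $\tau_X(\cO_X)=\td(T_X)$ is invertible.
\end{proof}

\section{Construction of framed covers}\label{s:construction}

Throughout this section, $(X,H)$ is as in Paragraph~\ref{num:settings} and $v\in\K_0(X)$ has rank zero.

\subsection{Roots of a trivial bundle}

\begin{prop}\label{prop:roots}
There is a cover $g:X_1\to X$, and a filtration of a trivial bundle $\cO_{X_1}^r$ by subbundles whose graded pieces are line bundles $L_1,\dots,L_r$, such that $g^*v$ and $T_g$ lie in the subring
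\[
R=\ZZ[L_1^{\pm1},\dots,L_r^{\pm1},H^{\pm1}]\subset\K_0(X_1).
\]
In setting \textup{(Q)}, the degree can be taken to be a power of $2$.
In the smooth case, $X_1$ can moreover be taken smooth.
\end{prop}

\begin{proof}
Write $v=F-F'$ with $F,F'$ vector bundles of constant rank.
Choose a surjection $(H^{-a})^{\oplus s}\to F'$, with kernel $F''$, and put $E=F\oplus F''$.
Then $v=E-sH^{-a}$.
Next choose an exact sequence of vector bundles
\[
0\to E'\to\cO_X^r\to E\otimes H^b\to0 .
\]
Apply Lemma~\ref{lm:split} to $E'$, then to its quotient by the line subbundle so obtained, and so on.
Do the same for $E\otimes H^b$.
On the resulting cover both bundles have complete flags, and together these form a complete flag of $\cO^r$.

Each bundle to which the lemma was applied is now a sum of some of the $L_i$ in $\K_0(X_1)$, and each line subbundle it produced is one of the $L_i$.
So the tangent class of every step lies in $R$, and hence so does their sum $T_g$.
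Also $E\in R$, whence $g^*v\in R$.
\end{proof}

\subsection{Symmetrization}

\begin{num}
For $\alpha\in\ZZ^r$ put $L^\alpha=\prod L_i^{\alpha_i}$.
Let $e_i$ be the $i$-th elementary symmetric polynomial.
The flag induces filtrations of the exterior powers of $\cO^r$, which give
\[
e_i(L_1,\dots,L_r)=\Lambda^i\cO^r=\tbinom ri=e_i(1,\dots,1).
\]
A symmetric Laurent polynomial with integer coefficients is an integral polynomial in $e_1,\dots,e_r$ and $e_r^{-1}$.
It therefore takes the same value at $(L_1,\dots,L_r)$ and at $(1,\dots,1)$.
In particular
\begin{equation}\label{eq:sym}
\sum_{\sigma\in\mathfrak S_r}L^{\sigma\alpha}=r!\quad\text{in }\K_0(X_1),\text{ for every }\alpha\in\ZZ^r.
\end{equation}
We call a monomial $L^\alpha H^n$ \emph{admissible} if $L^{\sigma\alpha}H^n$ is globally generated for all $\sigma\in\mathfrak S_r$.
For fixed $\alpha$ this holds for all large $n$, since $H$ is ample.
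\end{num}

\begin{prop}\label{prop:monoid}
Modulo the additive subgroup $\ZZ[H]$, every element of $R$ is a finite sum of classes $M-M^e$ with $M$ admissible and $e\ge2$.
In setting \textup{(Q)}, one may require $e\le d+1$.
\end{prop}

\begin{proof}
Let $\mathcal M\subset R/\ZZ[H]$ be the submonoid generated by these classes, with the stated restriction on $e$ in setting (Q).

We claim that $\mathcal M$ is a group.
Let $M=L^\alpha H^n$ be admissible and put $M_\sigma=L^{\sigma\alpha}H^n$, which is also admissible.
By \eqref{eq:sym}, applied to $\alpha$ and to $e\alpha$,
\[
\sum_{\sigma}(M_\sigma-M_\sigma^e)=r!\,(H^n-H^{ne})\in\ZZ[H].
\]
So the inverse of $M-M^e$ is $\sum_{\sigma\ne1}(M_\sigma-M_\sigma^e)$, which lies in $\mathcal M$.

Since $\mathcal M$ is a group, \eqref{eq:unipotent} shows that it contains the class of every admissible $M$.
Fix $\alpha$, and choose $n_0$ such that $L^\alpha H^n$ is admissible for all $n\ge n_0$.
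For any $j\in\ZZ$ we have $H^{j-n_0}\in\ZZ[H]$ by Paragraph~\ref{num:unipotent}.
Thus $L^\alpha H^j$ is an integral combination of the $L^\alpha H^n$ with $n\ge n_0$, and its class lies in $\mathcal M$.
These monomials span $R$.
\end{proof}

\subsection{The existence theorem}

\begin{thm}\label{thm:main}
There is a cover $f:Y\to X$ with $T_f-f^*v\in\ZZ[H]$.
If $H=\cO_X$, it is $v$-framed.
In setting \textup{(Q)}, its degree can be taken to divide a power of $(d+1)!$.
In the smooth case, $Y$ can moreover be taken smooth.
\end{thm}

\begin{proof}
Let $g:X_1\to X$ be as in Proposition~\ref{prop:roots}.
By Proposition~\ref{prop:monoid},
\[
g^*v-T_g\equiv\sum_{j=1}^s(M_j-M_j^{e_j})\pmod{\ZZ[H]}
\]
with the $M_j$ globally generated.
Apply Lemma~\ref{lm:root} successively to the pullbacks of $M_1,\dots,M_s$.
This gives a cover $h:Y\to X_1$ of degree $\prod e_j$ with $T_h=\sum_j(M_j-M_j^{e_j})$.
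For $f=g\circ h$ we get
\[
T_f=T_h+h^*T_g\equiv f^*v\pmod{\ZZ[H]}.
\]
If $H$ is trivial, then $T_f-f^*v$ is an integer of rank zero, so it vanishes.
The assertions on the degree and on smoothness hold at each step.
\end{proof}

\section{Main results and applications}\label{s:applications}

\subsection{Untwisted fundamental classes}

\begin{num}
Let $p:X\to S$ be a smoothable lci morphism, separated and of finite type, of constant virtual dimension $d$.
Its fundamental class $\eta_p$ lies in the bivariant theory $H(X/S,T_p)$ of the sphere spectrum, and these classes are compatible with composition \cite[Theorem~3.3.2]{DJK}.
Suppose that $X$ is affine.
By Theorem~\ref{thm:main} there is a $(d-T_p)$-framed cover $f:Y\to X$.
Choose a path in the K-theory space realizing the equality $T_f=f^*(d-T_p)$.
Associativity and the projection formula then give a class
\[
f_*(\eta_{p\circ f})\simeq f_*(\eta_f).\eta_p\in H(X/S,d),
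\]
twisted only by the trivial bundle of rank $d$.
If $S$ is the spectrum of a field of characteristic zero, its image in $\CH_d(X)$ is $\deg(f)[X]$.
\end{num}

\subsection{Covers by complete intersections}

\begin{cor}\label{cor:affine}
Let $k$ be a field and $X\subset\AA^n_k$ a closed local complete intersection of pure dimension $d\geq1$.
There is a complete intersection $Y\subset\AA^{n+j}_k$, for some $j$, such that the projection to $\AA^n_k$ induces a cover $Y\to X$.
If $X$ is smooth and $k$ has characteristic zero, $Y$ can be taken smooth.
\end{cor}

\begin{proof}
Take a $(d-T_{X/k})$-framed cover $Y\to X$, so that $T_{Y/k}=d$.
Embed $Y$ in $\AA^n\times\AA^i$ over $\AA^n$, with ideal $I$.
The module $I/I^2$ is stably free.
After adding coordinates which vanish on $Y$, we may assume that it is free, with basis the classes of $f_1,\dots,f_t\in I$.
By Nakayama's lemma there is $s\in1+I$ such that the $f_i$ generate $I$ after inverting $s$.
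Then $Y$ is isomorphic to $V(f_1,\dots,f_t,sz-1)\subset\AA^{n+i+1}$, which has codimension $t+1$.
\end{proof}

\begin{cor}
Let $X$ be a smooth affine variety of dimension $d\geq1$ over an algebraically closed field of characteristic zero, and let $E$ be any vector bundle of rank $d$ on $X$.
There is a cover $f:Y\to X$ with $Y$ smooth and $T_Y\simeq f^*E$.
\end{cor}

\begin{proof}
Take a smooth $(E-T_X)$-framed cover.
Then $T_Y$ and $f^*E$ are stably isomorphic.
By Suslin's cancellation theorem \cite{Sus}, stably isomorphic bundles of rank $d$ on a $d$-dimensional affine variety over an algebraically closed field are isomorphic.
\end{proof}

\begin{cor}\label{cor:projective}
Let $X$ be a smooth projective variety of dimension $d\geq1$ over a field of characteristic zero, and let $H$ be ample and globally generated.
There are a cover $Y\to X$ with $Y$ smooth, and integers $e_1,\dots,e_s\ge2$, such that
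\[
T_Y=(d+s+1)H-1-\sum_{i=1}^sH^{e_i}\quad\text{in }\K_0(Y).
\]
This is the formula for a complete intersection of type $(e_1,\dots,e_s)$ in $\PP^{d+s}$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main}, applied to $v=d-T_X$, gives a smooth cover $Y_0$ with $T_{Y_0}\in\ZZ[H]$.
The class $y=T_{Y_0}-(d+1)H+1$ has rank zero.
By \eqref{eq:unipotent} it can be written $y_1-y_2$, where each $y_i$ is a sum of classes $H-H^e$ with $e\ge2$.
Lemma~\ref{lm:root} provides a smooth $y_2$-framed cover $Y\to Y_0$.
Then $T_Y=(d+1)H-1+y_1$.
\end{proof}

\subsection{Normal bundles in codimension two}\label{ss:examples}

From now on the base field is $\CC$, and topological terms refer to the classical topology.

\begin{lm}\label{lm:lift}
Let $B\subset\AA^N$ be a closed subvariety of codimension at least two, and let $V=\AA^N-B$.
Let $\sigma:K\to V$ be a null-homotopic continuous map from a compact metric space, and let $b\geq1$.
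There are a morphism $\Psi:\AA^n\to V$ and a continuous map $\tilde\sigma:K\to\AA^n$ such that:
\begin{enumerate}
\item $\Psi\circ\tilde\sigma=\sigma$;
\item the locus where $\Psi$ is not smooth has codimension at least $b$ and does not meet $\tilde\sigma(K)$.
\end{enumerate}
\end{lm}

\begin{proof}
\emph{Shears.}
Let $y\in V$.
The lines through $y$ which meet the closure $\bar B\subset\PP^N$ sweep out a set of dimension at most $N-1$.
So for a general vector $w$, the projective line through $y$ with direction $w$ misses $\bar B$.
The projection $\AA^N\to\AA^N/\CC w$ is then finite on $B$, and the image of $B$ is closed and does not contain the image of $y$.
Hence there is a polynomial $p$, invariant under translation by $\CC w$, with $p|_B=0$ and $p(y)\ne0$.

By quasi-compactness we obtain finitely many such pairs $(p_1,w_1),\dots,(p_q,w_q)$ for which the vectors $p_i(y)w_i$ span $\CC^N$ at every $y\in V$.
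The maps $\theta_i^t(y)=y+tp_i(y)w_i$ are automorphisms of $\AA^N$ fixing $B$ pointwise, so they preserve $V$.
Put
\[
s:V\times\AA^q\to V,\qquad s(y,t)=\theta_q^{t_q}\circ\dots\circ\theta_1^{t_1}(y).
\]
Then $s(y,0)=y$, each $s(-,t)$ is an automorphism, and each $s(y,-)$ is smooth at $0$.

\emph{Iteration.}
Let $\sigma_u$, $0\le u\le1$, be a homotopy from a constant map $y_0$ to $\sigma$.
Define $\Psi_j:(\AA^q)^j\to V$ by $\Psi_0=y_0$ and $\Psi_j(x,t)=s(\Psi_{j-1}(x),t)$.
Let $C_j$ be the locus where $\Psi_j$ is not smooth.
The properties of $s$ give
\[
C_j\subset C_{j-1}\times\AA^q,\qquad C_j\cap\big((\AA^q)^{j-1}\times0\big)=\emptyset .
\]
Thus the fibres of $C_j\to C_{j-1}$ are proper closed subsets of $\AA^q$.
By induction, $C_j$ has codimension at least $j$.

\emph{Lifting.}
Let $\mathcal H\subset V\times\CC^q$ be the orthogonal complement of the kernel of $\partial_ts(y,0)$.
The map $(y,t)\mapsto(y,s(y,t))$ restricts to a diffeomorphism from a neighbourhood of the zero section of $\mathcal H$ onto a neighbourhood of the diagonal of $V\times V$.
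For a fine enough subdivision $0=u_0<\dots<u_l=1$, there are therefore continuous maps $t_i:K\to\CC^q$ with $\sigma_{u_i}=s(\sigma_{u_{i-1}},t_i)$.
Choose $j>\max(l,b)$, and take $\Psi=\Psi_j$ and $\tilde\sigma=(t_1,\dots,t_l,0,\dots,0)$.
\end{proof}

\begin{prop}\label{prop:example}
Let $d\ge2$ and $m=\lfloor d/2\rfloor$.
There are a smooth connected closed subvariety $Z\subset\AA^{d+2}$ of dimension $d$, with normal bundle $N_Z$, and a continuous map $\iota:\CC\PP^m\to Z$ such that
\[
\iota^*N_Z\simeq\cO(-1)\oplus\CC
\]
as topological complex vector bundles.
\end{prop}

\begin{proof}
Put $r=m+1$.
Let $V\subset\Hom(\CC^{r+1},\CC^r)$ be the open set of maps of rank at least $r-1$; its complement has codimension $6$.
The maps of rank exactly $r-1$ form a smooth closed subvariety $\Sigma\subset V$ of codimension $2$, with normal bundle $N_\Sigma=\Hom(\ker,\operatorname{coker})$.

For a line $\ell\subset\CC^r$, let $P_\ell$ be the orthogonal projection onto $\ell$, and define
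\[
\sigma:\CC\PP^m\to\Sigma,\qquad\sigma(\ell)=(1-P_\ell\mid0).
\]
The kernel of $\sigma(\ell)$ is $\ell\oplus\CC$ and its cokernel is $\ell$.
Hence $\sigma^*N_\Sigma\simeq\CC\oplus\cO(-1)$.
The matrices $(1-uP_\ell\mid0)$, $0\le u\le1$, lie in $V$, so $\sigma$ is null-homotopic as a map to $V$.

Apply Lemma~\ref{lm:lift} with $b=d+3$, and let $C\subset\AA^n$ be the locus where $\Psi$ is not smooth.
After adding unused variables we may assume $n>d+2$.
The variety $\Psi^{-1}(\Sigma)-C$ is smooth of codimension $2$, with normal bundle $\Psi^*N_\Sigma$.
Let $Z^\circ$ be its connected component containing $\tilde\sigma(\CC\PP^m)$.

A general affine subspace $\Lambda\subset\AA^n$ of dimension $d+2$ misses $C$ and is transverse to $Z^\circ$.
Then $Z=Z^\circ\cap\Lambda$ is open and closed in $\Psi^{-1}(\Sigma)\cap\Lambda$.
It is therefore a smooth closed subvariety of $\Lambda\simeq\AA^{d+2}$, with normal bundle $\Psi^*N_\Sigma|_Z$.

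We now use the Lefschetz theorem for quasi-projective varieties \cite[Part~II, \S\S1.1 and 5.1]{GM}: for a smooth connected locally closed subvariety of projective space, the inclusion of a general linear section of dimension $d$ is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$.
Thus $Z$ is connected.
Since $\CC\PP^m$ is a CW complex of dimension $2m\le d$, the map $\tilde\sigma$ is homotopic in $Z^\circ$ to a map $\iota$ with values in $Z$.
Finally $\iota^*N_Z\simeq\tilde\sigma^*\Psi^*N_\Sigma=\sigma^*N_\Sigma$.
\end{proof}

\subsection{Application: multiplicities}

The \emph{multiplicity} of an irreducible scheme is the length of its local ring at the generic point.

\begin{thm}\label{thm:mult}
Let $Z$ and $m$ be as in Proposition~\ref{prop:example}.
The integer $\lcm(1,\dots,m+1)$ divides:
\begin{enumerate}
\item the degree of every $(d-T_Z)$-framed cover of $Z$;
\item the multiplicity of every complete intersection $Y$, in any affine space, with $Y_{\mathrm{red}}\simeq Z$.
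\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\mu$ be the degree.
Since $d-T_Z=N_Z-2$, Proposition~\ref{prop:todd} shows that $\mu\td(N_Z)$ is the Chern character of a vector bundle on $Z$.
Pass to singular cohomology and pull back along $\iota$.
Put $x=c_1(\cO(-1))$ and $\gamma=1-e^{-x}=\ch(1-\cO(1))$.
The Chern character maps $\K^0(\CC\PP^m)$ onto the lattice with basis $1,\gamma,\dots,\gamma^m$.
On the other hand
\[
\iota^*\td(N_Z)=\frac{x}{1-e^{-x}}=\frac{-\log(1-\gamma)}{\gamma}=\sum_{i=0}^m\frac{\gamma^i}{i+1}.
\]
So $i+1$ divides $\mu$ for $0\le i\le m$.

(2) As $Z$ is smooth and $Y$ is affine, the nilpotent immersion $Z\to Y$ has a retraction $\rho:Y\to Z$.
It is finite, because the powers of the nilradical give a finite filtration of $\cO_Y$ with coherent graded pieces on $Z$.
It is flat and lci, because $Y$ is a complete intersection and $Z$ is smooth of the same dimension.
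Its degree is the multiplicity of $Y$.
Finally $T_\rho=T_{Y/\CC}-\rho^*T_Z=\rho^*(d-T_Z)$, so (1) applies.
\end{proof}

\begin{rem}
For these varieties, every prime $p\le d/2+1$ divides the degree of every $(d-T_Z)$-framed cover.
By Theorem~\ref{thm:main}, primes $p>d+1$ are never needed in dimension $d$.
The bound on the primes in that theorem is thus optimal up to a factor of two.
\end{rem}

\begin{df}
Let $Y\subset Y'$ be local complete intersections of codimension $c$ in affine space.
We call $Y'$ an \emph{elementary thickening} of $Y$ if there is $e\ge2$ such that, locally along $Y$, their ideals have the form
\[
I=(f_1,\dots,f_c),\qquad I'=(f_1,\dots,f_{c-1},f_c^e),
\]
and $Y'$ has the same support as $Y$.
This includes Ferrand's doubling and Boraty\'nski's ideals $(f_1,\dots,f_{c-1})+I^e$.
\end{df}

\begin{prop}\label{prop:towers}
Let $Z$ and $m$ be as in Proposition~\ref{prop:example}, let $2\le c\le m$, and regard $Z$ as a subvariety of $\AA^{d+2}\subset\AA^{d+c}$.
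No finite succession of elementary thickenings of $Z$ is a complete intersection.
\end{prop}

\begin{proof}
We show by induction that the normal bundle $N$ of each thickening, restricted to $Z$ and pulled back to $\CC\PP^m$, has total Chern class $1+ax$ with $a>0$.
In particular it is not trivial.
For $Z$ itself, $a=1$.

Consider an elementary thickening.
The sheaf $Q=I/(I'+I^2)$ is a line bundle on $Y$, and there is an exact sequence
\[
0\to Q^{e}\to I'/II'\to I/I^2\to Q\to0,
\]
whose first map is induced by $I^e\subset I'$.
Thus $Q^{-1}$ is a subbundle of $N$, and the new normal bundle has class $N-Q^{-1}+Q^{-e}$.

Write $\iota^*c_1(Q^{-1})=bx$ with $b\in\ZZ$.
Since $N\otimes Q$ has a nowhere vanishing section,
\[
0=\iota^*c_c(N\otimes Q)=(-b)^{c-1}(a-b)\,x^c .
\]
As $c\le m$, we get $b=0$ or $b=a$.
The new total Chern class is $(1+ax)(1+ebx)/(1+bx)$.
It equals $1+ax$ in the first case and $1+eax$ in the second.
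\end{proof}

\end{document}
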